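\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\UU}{\mathrm{U}}
\newcommand{\Symp}{\operatorname{Symp}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\bd}{\partial}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}

\title[Symplectomorphisms of Milnor fibres]{Symplectomorphisms of Milnor fibres \\ that are not products of Dehn twists}
\author{Claude}
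\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the symplectic mapping class group of a Milnor fibre need not be generated by Dehn twists along Lagrangian spheres. Generation fails for every isolated hypersurface singularity of large multiplicity in each complex dimension $n\geq 4$ congruent to $0$ or $3$ modulo $4$, and in each dimension $n\geq 4$ for which some homotopy $(2n+1)$-sphere bounds no parallelizable manifold. For $n\equiv 3 \pmod 4$, the missing symplectomorphism can be chosen smoothly isotopic to the identity. The examples are monodromies of contact open books, moved into the Milnor fibre by a polynomially convex embedding of the page.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Arnold observed in \cite{Arn95} that the monodromy of a Milnor fibration can be taken symplectic. For a node this gives the \emph{Dehn twist} along a Lagrangian sphere, and Seidel \cite{Sei99} showed that these maps carry information which smooth topology does not see. They have been the main source of symplectic mapping classes ever since. A basic question is whether they account for all compactly supported mapping classes of the manifolds where they first appeared, the Milnor fibres of isolated hypersurface singularities.

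For plane curves the answer is positive, by the theorem of Dehn and Lickorish. In complex dimension $2$ it is positive for the node \cite{Sei98} and for the singularities $A_k$ \cite{Eva11,Wu14}. In higher dimensions, the boundary fibred twist of a homogeneous singularity is a product of Dehn twists \cite{AA16}. The exotic symplectomorphisms of $T^*S^n$ in \cite{DRE15} are also obtained from Dehn twists, by changing the parametrization of the sphere.

For other manifolds, several negative results are known. Hacking and Keating \cite{HK21} constructed new kinds of symplectomorphisms of Weinstein $4$-manifolds. Sheridan and Smith \cite{SS20} found symplectic K3 surfaces with no Lagrangian spheres and infinite mapping class group. Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz showed that squared twists need not generate the symplectic Torelli group of a closed simply connected $4$-manifold, answering a question of Donaldson (see \cite{Kon26}). As far as we know, the question for Milnor fibres has remained open in every dimension above one. Here we answer it negatively.

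We first fix some notation. Let $f\colon(\CC^{n+1},0)\to(\CC,0)$ have an isolated critical point, and let $M_f$ be its completed Milnor fibre, a Weinstein manifold of real dimension $2n$. The \emph{multiplicity} of $f$ is its order of vanishing at $0$. By a \emph{product of Dehn twists} we mean a finite product of twists and inverse twists along arbitrary Lagrangian embeddings $S^n\to M_f$. The spheres need not be vanishing cycles, and all parametrizations are allowed. Isotopies of $M_f$ have compact support. Finally, $\Theta_{2n+1}$ is the group of homotopy $(2n+1)$-spheres, and $bP_{2n+2}$ is the subgroup of those that bound parallelizable manifolds.

\begin{theorem}\label{thm:main}
Let $n\geq 4$. Suppose that $n\equiv 0,3\pmod 4$, or that $\Theta_{2n+1}\neq bP_{2n+2}$. Then there is an integer $d(n)$ such that, for every isolated singularity $f\colon(\CC^{n+1},0)\to(\CC,0)$ of multiplicity at least $d(n)$, the group $\pi_0\Symp_c(M_f)$ is not generated by Dehn twists.
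\end{theorem}

Two different obstructions are involved. The first is visible in smooth topology.

\begin{theorem}\label{thm:smooth}
Let $n\geq 4$, and suppose that some homotopy $(2n+1)$-sphere bounds no compact $n$-connected manifold. If $f$ has large enough multiplicity, then $M_f$ has a compactly supported symplectomorphism which is not smoothly isotopic to a product of Dehn twists.
\end{theorem}

The second obstruction is not determined by the smooth isotopy class.

\begin{theorem}\label{thm:trivial}
Let $n\equiv 3\pmod 4$ and $n\geq 7$. If $f$ has large enough multiplicity, then $M_f$ has a compactly supported symplectomorphism which is smoothly isotopic to the identity, but is not symplectically isotopic to a product of Dehn twists.
\end{theorem}

In both cases we start from a stably framed homotopy sphere $\Sigma$. It carries a contact structure in the corresponding stable class \cite{BEM15}, and hence an open book with Weinstein page $P$ and symplectic monodromy $\phi$ \cite{Gir02}. We embed $P$ in $M_f$ and extend $\phi$ by the identity. A factorization into Dehn twists would give a null-bordism of $\Sigma$ on which the framing extends below the middle dimension, and we choose $\Sigma$ so that there is none. The framed spheres that we use, and the arithmetic obstruction behind Theorem \ref{thm:trivial}, come from the work of Bowden, Crowley and Stipsicz \cite{BCS15} on spheres without Stein fillings.

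The difficulty is that we have no control over $P$, while the embedding has to respect trivializations of the tangent bundles. This is solved by the next result, whose terms are defined in Section \ref{sec:milnor}.

\begin{theorem}\label{thm:embedding}
Let $P$ be a connected framed Weinstein domain of dimension $2n\geq 4$. There is an integer $d(P)$ such that $P$ has a framed conformal embedding into $M_f$ for every isolated singularity $f\colon(\CC^{n+1},0)\to(\CC,0)$ of multiplicity at least $d(P)$.
\end{theorem}

We realize $P$ as a polynomially convex piece of a complex hypersurface in $\CC^{n+1}$, one handle at a time. The cores have dimension less than $n+1$, so the generic polynomial convexity of totally real submanifolds \cite{FR93,LW09,AW19} applies to each of them. Extending K\"ahler potentials from holomorphically convex sets is a classical device, see \cite{DS95}. Gayet \cite{Gay22} transplanted pieces of affine hypersurfaces into hypersurfaces of large degree in order to produce Lagrangians there.

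\begin{remark}
By the tables in \cite{IWX23}, Theorem \ref{thm:main} applies to every $n$ between $4$ and $20$ other than $5$ and $13$. We do not settle the question in the dimensions that it omits, which include $n=2,3$. The proof gives no explicit value for $d(n)$.
\end{remark}

\subsection*{Outline}
Section \ref{sec:milnor} fixes the conventions on framings and Milnor fibres. Section \ref{sec:convex} constructs the polynomially convex embedding, and Section \ref{sec:embedding} deduces Theorem \ref{thm:embedding}. In Section \ref{sec:books} we turn factorizations into null-bordisms and prove Theorem \ref{thm:smooth}. Section \ref{sec:spheres} contains the second obstruction. In Section \ref{sec:isotopy} we correct the smooth isotopy class, and prove Theorems \ref{thm:trivial} and \ref{thm:main}.

\section{Framings and Milnor fibres}\label{sec:milnor}

We follow \cite{CE12} for Liouville, Weinstein and Stein structures. Symplectic vector bundles are regarded as complex ones by choosing a compatible complex structure.

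\begin{definition}
A \emph{framing} of a symplectic manifold $(P,\omega)$ of dimension $2n$ is a homotopy class of complex trivializations $TP\oplus\CC\cong\CC^{n+1}$. An embedding $\iota\colon(P,\omega)\to(P',\omega')$ of codimension zero is \emph{conformal} if $\iota^*\omega'=c\,\omega$ for a constant $c>0$. If both manifolds are framed, $\iota$ is \emph{framed} if it pulls back one framing to the other.
\end{definition}

A Weinstein domain of dimension $2n$ has the homotopy type of an $n$-complex, so its framings are the same as its stable complex framings. Framings can be transported along any path of symplectic forms.

\begin{lemma}\label{lem:homotopy}
Let $(P,\lambda_t)$, $t\in[0,1]$, be a homotopy of framed Liouville domains. Then there is a framed conformal embedding $(P,d\lambda_0)\to(P,d\lambda_1)$.
\end{lemma}

\begin{proof}
By \cite[Proposition 11.8]{CE12}, there is a family of symplectomorphisms from the completion of $(P,\lambda_0)$ to that of $(P,\lambda_t)$, starting at the identity. Restrict the last one to $P$, and compose with the backward Liouville flow for a long time. Framings are respected by continuity.
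\end{proof}

Let $f$ have an isolated critical point, and let $B\subset\CC^{n+1}$ be a Milnor ball. Consider small perturbations $\tilde f$ of $f$ by polynomials of degree at most some fixed number. When $V=\tilde f^{-1}(0)\cap B$ is smooth, it is a Stein domain with potential $|z|^2$. The form $d\tilde f$ trivializes its normal bundle, and this gives the \emph{canonical framing}
$$
TV\oplus\CC\cong T\CC^{n+1}|_V .
$$
The perturbations with smooth zero set form a connected set, since the others lie in a proper analytic subset. So $V$ is well defined up to homotopy of framed Liouville domains. It is the compact Milnor fibre, and $M_f$ is its completion.

We use one property of Dehn twists. If $S\colon S^n\to \Int V$ is a Lagrangian embedding, then $\tau_S$ is the monodromy of a symplectic Lefschetz fibration over the disc with fibre $V$ and one critical point \cite[Section 1]{Sei03}. Its total space is obtained from $V\times D^2$ by attaching a handle of index $n+1$.

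\section{Polynomially convex Stein domains}\label{sec:convex}

We denote by $\widehat E$ the polynomial hull of a compact set $E\subset\CC^{n+1}$. If $E$ is polynomially convex and $U$ is a neighborhood of $E$, then $\widehat{E'}\subset U$ for every compact set $E'$ in a small enough neighborhood of $E$. By a \emph{Stein function} we mean a strictly plurisubharmonic Morse exhaustion with finitely many critical points. Its stable discs are taken for the gradient of the associated K\"ahler metric, and they are totally real.

\subsection{Tools from complex analysis}
We need four known results.

\begin{enumerate}
\item[(A)] \emph{Surrounding} \cite[Theorem 8.5]{CE12}. Let $\rho$ be a Stein function on a manifold $N$, and $a$ a regular value. Suppose that the first critical level above $a$ contains a single critical point, of positive index, with stable disc $\Delta\subset\{\rho\geq a\}$. Put $S=\{\rho\leq a\}\cup\Delta$. For every neighborhood $U$ of $S$ there are a Stein function $\rho'$ and a regular value $c$ with
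$$
S\subset\{\rho'\leq c\}\subset U .
$$
Moreover, $\rho'$ has the same critical points as $\rho$, with the same indices, and the same level sets outside a compact set. In particular, $S$ is $\cO(N)$-convex.

\item[(B)] \emph{Approximation of $1$-jets} (\cite[Theorem 3.2 and its proof]{For04}, see also \cite{MWO11}). Let $\Omega$ and $\Omega\cup\Delta$ be compact $\cO(N)$-convex sets in a Stein manifold $N$, with $\Delta\setminus\Omega$ a smooth totally real submanifold. Let $\Phi$ be a holomorphic map to $\CC^{n+1}$ defined near $\Omega$. Let $g\colon\Delta\to\CC^{n+1}$ be smooth, and let $A\colon TN|_\Delta\to\CC^{n+1}$ be a smooth complex linear extension of $dg$, with $(g,A)=(\Phi,d\Phi)$ near $\Delta\cap\Omega$. Then there are maps $F_\nu$, each holomorphic near $\Omega\cup\Delta$, whose $1$-jets converge uniformly to $(\Phi,d\Phi)$ on $\Omega$ and to $(g,A)$ on $\Delta$.

\item[(C)] \emph{Generic convexity} \cite[Theorem 1.4]{AW19}. Let $L\subset\CC^{n+1}$ be compact and polynomially convex. Let $g\colon\Delta\to\CC^{n+1}$ be a smooth totally real embedding of a compact manifold of dimension at most $n$, possibly with boundary. After an arbitrarily $C^1$-small smooth perturbation of $g$, fixed on $g^{-1}(L)$, the set $L\cup g(\Delta)$ is polynomially convex.

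\item[(D)] \emph{Localization of hulls} (\cite[Proposition 4]{LW09}, in the form \cite[Proposition 3.2]{AW19}). Let $g$ be as in (C), and let $U'\Subset U\Subset\CC^{n+1}$ be open. There is a neighborhood $T$ of $g(\Delta)$ with the following property. If $L\subset U'$ is compact, $\tilde g$ is sufficiently $C^1$-close to $g$, and $E=L\cup\tilde g(\Delta)$ satisfies $\widehat E\subset U'\cup T$, then $\widehat E\setminus E\subset U$.
\end{enumerate}

The next lemma lets us pass from a rough bound on a hull to an exact one.

\begin{lemma}\label{lem:hull}
Let $N$ be a Stein manifold of dimension $n+1$, and $\Psi\colon O\to\CC^{n+1}$ a holomorphic embedding of an open subset. If $K\subset O$ is compact and $\cO(N)$-convex, and $\widehat{\Psi(K)}\subset\Psi(O)$, then $\Psi(K)$ is polynomially convex.
\end{lemma}

\begin{proof}
Let $\Psi(x)\in\widehat{\Psi(K)}$ and $h\in\cO(N)$. By the Oka--Weil theorem, $h\circ\Psi^{-1}$ is a uniform limit of polynomials on $\widehat{\Psi(K)}$. Hence $|h(x)|\leq\max_K|h|$. As $h$ is arbitrary, $x\in K$.
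\end{proof}

\subsection{The induction on handles}
Let $Q$ be a Stein manifold of dimension $n\geq2$, with a Stein function $\rho_0$ that has a single local minimum. Put $N=Q\times\CC$, let $w$ be the last coordinate, and identify $Q$ with $\{w=0\}$. Fix a complex trivialization $\vartheta$ of $TN|_Q=TQ\oplus\CC$.

\begin{definition}
Let $K\subset Q$ be compact. A holomorphic embedding $\Phi$ of a neighborhood of $K$ in $N$ into $\CC^{n+1}$ is \emph{adapted to $K$} if $\Phi(K)$ is polynomially convex and $d\Phi|_K$ is homotopic to $\vartheta|_K$.
\end{definition}

\begin{proposition}\label{prop:convex}
There is a Stein function $\rho$ on $Q$, with the same level sets as $\rho_0$ outside a compact set, and a regular sublevel set $K$ of $\rho$ which contains all its critical points and has an adapted embedding.
\end{proposition}

\begin{proof}
We use induction on the number of critical points in $K$. For a small sublevel set around the minimum, a holomorphic chart is adapted by Lemma \ref{lem:hull}.

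Suppose that $\Phi$ is adapted to a regular sublevel set $K=\{\rho\leq b\}$. We may assume that the remaining critical points have distinct values. Let $p$ be the lowest one; its index $k$ satisfies $1\leq k\leq n$. Choose $a<a_1<a_2<a_3<b$ so that $[a,b]$ contains no critical value. Let $\Delta$ be the stable disc of $p$ in $\{\rho\geq a\}$, and put
$$
S=\{\rho\leq a\}\cup\Delta\subset Q .
$$
By (A), $S$ is $\cO(Q)$-convex, and hence $\cO(N)$-convex.

\smallskip
\emph{Step 1: extension over the disc.} We claim that $G=\CC^{n+1}\setminus\Phi(K)$ is $n$-connected. A sphere of dimension at most $n$ in $G$ bounds a disc in $\CC^{n+1}$. By general position, this disc can be chosen to miss the image of the skeleton of $K$, which has dimension at most $n$. An ambient isotopy supported near $\Phi(K)$ moves $\Phi(K)$ into any given neighborhood of that image. Its inverse moves the disc into $G$ and fixes the sphere, which proves the claim.

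Let $\Delta'=\Delta\cap\{\rho\geq b+\delta\}$, for a small $\delta>0$. By the claim, the germ of $\Phi|_{\Delta'}$ along $\bd\Delta'$ extends to a map $\Delta'\to G$. After a homotopy of $\vartheta$, we may assume that $\vartheta=d\Phi$ on $\{\rho\leq b+2\delta\}$. The restriction of $\vartheta$ to $T\Delta'\otimes\CC\subset TN$ makes our extension a formal totally real immersion. By Gromov's relative $h$-principle \cite[Chapter 19]{EM02}, it is homotopic, relative to a neighborhood of $\bd\Delta'$, to a totally real immersion into $G$. Extend this by $\Phi$ to a map $g$ on $\Delta$. As $2k<2n+2$, general position makes $g$ an embedding. We have
\begin{equation}\label{eqn:disjoint}
g=\Phi \ \text{ on }\Delta\cap K,\qquad g^{-1}(\Phi(K))=\Delta\cap K .
\end{equation}
Lift the homotopy of complex monomorphisms on $T\Delta'\otimes\CC$ to a homotopy of trivializations of $TN|_{\Delta'}$. We obtain a complex trivialization $A$ of $TN|_\Delta$ which extends $dg$ and equals $d\Phi$ on $\Delta\cap K$. Together, $d\Phi$ and $A$ are homotopic to $\vartheta$ over $K\cup\Delta$.

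\smallskip
\emph{Step 2: polynomial convexity.} By (C), we can perturb $g$ so that $\Phi(K)\cup g(\Delta)$ is polynomially convex, and we adjust $A$ accordingly. Condition \eqref{eqn:disjoint} persists. Away from $\Delta\cap\bd K$ this follows from compactness. Near that sphere it holds because $\rho\circ\Phi^{-1}\circ g$ remains $C^1$-close to $\rho|_\Delta$, where $\rho$ is regarded as a function on $N$ independent of $w$.

We claim that the smaller set
$$
E=\Phi(\{\rho\leq a\})\cup g(\Delta)
$$
is polynomially convex. Its hull lies in $\Phi(K)\cup g(\Delta)$, so $\widehat E\setminus E\subset\Phi(K)$. The boundary of $\widehat E\setminus E$ in $\widehat E$ is therefore contained in $E\cap\Phi(K)=\Phi(S\cap K)$. By Rossi's local maximum principle \cite{Sto07}, $\widehat E\setminus E$ lies in the hull of $\Phi(S\cap K)$. That hull is contained in $\Phi(K)$, so it equals $\Phi(S\cap K)$ by Lemma \ref{lem:hull}. This is a subset of $E$, and hence $\widehat E=E$.

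\smallskip
\emph{Step 3: holomorphic approximation.} For a large constant $R$, put
$$
\Omega_i=\{\rho+R|w|^2\leq a_i\}\subset N,\qquad i=1,2,3 .
$$
We take $R$ so large that $\Omega_3$ lies in the domain of $\Phi$, and that $\Phi(\Omega_3)$ misses $g(\overline{\Delta\setminus K})$. Then $\Phi$ and $g$ define an injective map $F$ on $\Omega_3\cup\Delta$. The function $\rho+R|w|^2$ is a Stein function on $N$ with the same stable discs as $\rho$. So $\Omega_3\cup\Delta$ is $\cO(N)$-convex by (A), and (B) provides holomorphic approximations $F_\nu$.

The disc $\Delta$ is transverse to $\bd\Omega_3$. Hence any two nearby points of $\Omega_3\cup\Delta$ are joined in this set by a path whose length is comparable to their distance. It follows that the Lipschitz constant of $F_\nu-F$ tends to zero, while $F$ is bi-Lipschitz. For large $\nu$, then, $F_\nu$ is injective on $\Omega_3\cup\Delta$ and has invertible differential there. So it embeds a neighborhood of this set. Its differential is homotopic to $\vartheta$ over $S$.

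Apply (D) with $U'=\Phi(\Int\Omega_1)$ and $U=\Phi(\Int\Omega_2)$. The sets $F_\nu(S)$ converge to the polynomially convex set $E\subset U'\cup T$, so their hulls eventually lie in $U'\cup T$. Also $U\subset F_\nu(\Omega_3)$ for large $\nu$, since $F_\nu\to\Phi$ uniformly on $\Omega_3$. We conclude that
$$
\widehat{F_\nu(S)}\subset F_\nu(S)\cup U\subset F_\nu(\Omega_3\cup\Delta).
$$
By Lemma \ref{lem:hull}, $F_\nu(S)$ is polynomially convex. We fix such a $\nu$.

\smallskip
\emph{Step 4: the new sublevel set.} By (A), there are sublevel sets $K'=\{\rho'\leq c\}\subset Q$ that contain $S$ and lie in an arbitrarily small neighborhood of it. If the neighborhood is small enough, then the hull of $F_\nu(K')$ lies in the image of the embedding $F_\nu$, and $dF_\nu$ is homotopic to $\vartheta$ over $K'$. By Lemma \ref{lem:hull}, $F_\nu$ is adapted to $K'$. As $K'$ contains one more critical point than $K$, the induction is complete.
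\end{proof}

\section{Weinstein domains in Milnor fibres}\label{sec:embedding}

Polynomial convexity serves two purposes. It lets us approximate the defining function by a polynomial, and it lets us extend the K\"ahler potential.

\begin{lemma}\label{lem:potential}
Let $L\subset\CC^{n+1}$ be compact and polynomially convex, and let $u$ be strictly plurisubharmonic near $L$. There is a strictly plurisubharmonic function $v$ on $\CC^{n+1}$ which equals $u$ near $L$, and equals $C|z|^2-C'$ outside a compact set, for some constants $C,C'>0$.
\end{lemma}

\begin{proof}
Let $\chi$ be a cut-off function supported in the domain of $u$ and equal to $1$ on a neighborhood $U$ of $L$. By polynomial convexity, there is a smooth plurisubharmonic function $\sigma$ on $\CC^{n+1}$ which vanishes near $L$ and is strictly plurisubharmonic outside a compact subset of $U$. Then $v_1=\chi u+C_1\sigma$ is strictly plurisubharmonic for large $C_1$. Choose $r$ with $L\subset\{|z|<r\}$. On $\{|z|\leq 3r\}$, take a regularized maximum of $v_1$ and $C(|z|^2-4r^2)$. For large $C$, it equals the first function near $L$ and the second near $|z|=3r$. Extend it by the second.
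\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
By Lemma \ref{lem:homotopy}, we are free to deform $P$. We cancel all local minima but one, and deform the Weinstein structure to a Stein structure \cite[Theorem 1.1]{CE12}. Thus $P$ becomes a sublevel set of a Stein function $\rho_0$ on a manifold $Q$, with no critical points outside $P$. Let $\vartheta$ represent the framing, and take $\rho$, $K$ and an adapted embedding $\Phi$ from Proposition \ref{prop:convex}.

On a large common sublevel set of $\rho_0$ and $\rho$, linear interpolation between these functions gives a Liouville homotopy. The backward Liouville flow of $\rho$ carries this sublevel set into $K$. So it is enough to embed $(K,-dd^c\rho)$.

Near $\Phi(K)$ we have the functions
$$
u=(\rho+|w|^2)\circ\Phi^{-1},\qquad h=w\circ\Phi^{-1}.
$$
Let $v$ extend $u$ as in Lemma \ref{lem:potential}. Fix a compact polynomially convex neighborhood $L$ of $\Phi(K)$ in the domain of $h$. Suppose that a holomorphic function $\tilde h$ is uniformly close to $h$ on $L$. By the implicit function theorem and the Cauchy estimates, its zero set contains the image of an embedding
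$$
\iota\colon K\to\CC^{n+1},\qquad \iota(x)=\Phi(x,s(x)),
$$
where $s$ is holomorphic near $K$ and $C^2$-small. Then $v\circ\iota$ is $C^2$-close to $\rho$, so linear interpolation joins $-d^c(v\circ\iota)$ to $-d^c\rho$ through Liouville forms on $K$. The framing defined by $d\tilde h$ is close to $d\Phi$, because $dh(d\Phi(\bd_w))=1$. Hence it is homotopic to $\vartheta$.

By the Oka--Weil theorem, there is a polynomial $p$ so close to $h$ on $L$ that the previous paragraph applies to $p$ and to all holomorphic functions near $p$. Put $d=\deg p+1$. Let $f$ have multiplicity at least $d$, with Milnor ball $B$. For small $t>0$, define
$$
f_t(z)=f(z)+t^{d-1/2}\,p(z/t)-c_t ,
$$
where $|c_t|\leq t^d$ is chosen so that $V_t=f_t^{-1}(0)\cap B$ is smooth. The coefficients of $f_t-f$ tend to zero with $t$, so $V_t$ is a compact Milnor fibre of $f$. On the other hand,
$$
t^{1/2-d}f_t(tz)=p(z)+O(t^{1/2})
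$$
uniformly on $L$. Taking this function as $\tilde h$, we get an embedding $t\,\iota\colon K\to V_t$. It pulls back the potential $v(z/t)$ to $v\circ\iota$, and the canonical framing to $\vartheta$.

For small $t$, the potential $v(z/t)$ equals $Ct^{-2}|z|^2-C'$ near $\bd B$. Linear interpolation with $|z|^2$ is therefore a Liouville homotopy on $V_t$. Lemma \ref{lem:homotopy} now gives the required embedding, with $d(P)=d$.
\end{proof}

\section{Open books and null-bordisms}\label{sec:books}

Let $V$ be a Weinstein domain of dimension $2n$, and $\psi$ a diffeomorphism of $V$ which is the identity near $\bd V$. The \emph{open book} $Y(V,\psi)$ is the union of the mapping torus of $\psi$ with $\bd V\times D^2$. The complement of a thickened page is again a thickened page, so $Y(V,\psi)$ is obtained from $V$, up to homotopy, by attaching cells of dimension at least $n+1$.

If $\psi$ is symplectic, then $TY(V,\psi)\oplus\RR$ has a natural complex structure. Over the mapping torus, it is the sum of the vertical tangent bundle and the tangent bundle of $D^2$. Near $\bd V\times D^2$, it is the tangent bundle of $V\times D^2$. This structure depends only on the symplectic isotopy class of $\psi$. If the open book supports a contact structure, it is the stable complex structure which that contact structure defines.

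\subsection{The symplectomorphism of a framed sphere}\label{ss:construction}
Let $\Sigma$ be a homotopy $(2n+1)$-sphere with a stable framing $\vartheta$; such framings always exist \cite{KM63}. The framing defines a stable complex structure. This structure is induced by an almost contact structure, since the map $\SO(2n+1)/\UU(n)\to\SO/\UU$ is $(2n+1)$-connected. By \cite{BEM15}, every almost contact structure on a closed manifold is homotopic to a contact structure. By the theorem of Giroux and Mohsen \cite{Gir02} (see also \cite{HH19}), the latter is supported by an open book with Weinstein page. So
$$
\Sigma=Y(P,\phi),
$$
where $P$ is a connected Weinstein domain, $\phi$ is a symplectomorphism equal to the identity near $\bd P$, and $\vartheta$ is a stable \emph{complex} framing of the open book. Its restriction to a page is a framing of $P$.

Let $\iota\colon P\to M_f$ be a framed conformal embedding. Then $\iota\phi\iota^{-1}$ is symplectic, and we denote by $\phi_f\in\Symp_c(M_f)$ its extension by the identity. In what follows, $V\subset M_f$ is a copy of the compact Milnor fibre, enlarged by the Liouville flow so that its interior contains $\iota(P)$ and the supports of all the maps and isotopies considered.

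\begin{lemma}\label{lem:W0}
There is an almost complex cobordism $W_0$ from $\Sigma$ to $Y(V,\phi_f)$, with a stable complex framing that extends $\vartheta$ and restricts to the canonical framing on a page $V$.
\end{lemma}

\begin{proof}
Identify $P$ with $\iota(P)$, and put $C=V\setminus\Int P$. Attach $C\times D^2$ to $\Sigma\times[0,1]$ along the neighborhood $\bd P\times D^2$ of the binding in $\Sigma\times\{1\}$. Since $\phi_f$ is the identity on $C$, the new boundary is $Y(V,\phi_f)$. The complex structure extends as $TC\oplus TD^2$.

The resulting cobordism is homotopy equivalent to $\Sigma\cup_PV$, where $P\subset\Sigma$ is a page. The framing $\vartheta$ of $\Sigma$ and the canonical framing of $V$ are homotopic over $P$, because $\iota$ is framed. So they glue.
\end{proof}

\subsection{Factorizations}

\begin{proposition}\label{prop:bordism}
Suppose that $\phi_f$ is smoothly isotopic to a product of Dehn twists. Then $\Sigma$ bounds a compact manifold $W$ obtained from $W_0$ by attaching handles of index at least $n+1$. If the isotopy is symplectic, then the stable complex structure of $W_0$ extends over $W$.
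\end{proposition}

\begin{proof}
For any symplectomorphism $\psi$ of $V$ equal to the identity near $\bd V$, inserting a Lefschetz critical point gives an almost complex cobordism from $Y(V,\psi)$ to $Y(V,\tau_S\psi)$. It consists of one handle of index $n+1$. Turned upside down, it is a stably complex cobordism in the opposite direction. As its dimension is $2n+2$, it again consists of one handle of index $n+1$.

Removing the factors of the product one at a time, we get a cobordism from $Y(V,\phi_f)$ to $Y(V,\id)=\bd(V\times D^2)$ made of handles of index $n+1$. We close it off with $V\times D^2$, which is built on its boundary from handles of index at least $n+2$.

The isotopy is used only to identify $Y(V,\phi_f)$ with the open book of the product. If it is symplectic, this identification respects the stable complex structures, and the structures on all the pieces glue.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
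Let $\Sigma$ be a homotopy sphere as in the statement, with any stable framing. By Theorem \ref{thm:embedding}, $\phi_f$ is defined whenever the multiplicity of $f$ is at least $d(P)$. Suppose that it is smoothly isotopic to a product of Dehn twists, and take $W$ from Proposition \ref{prop:bordism}.

The stable tangent bundle of $W$ is trivial over $W_0$, and hence over the $n$-skeleton. Its classifying map therefore lifts to the $n$-connected cover of $B\mathrm{O}$. Surgery below the middle dimension in the interior of $W$ then makes $W$ $n$-connected. This contradicts the choice of $\Sigma$.
\end{proof}

\section{A twisted framing of the standard sphere}\label{sec:spheres}

From now on, $n\equiv3\pmod4$ and $n\geq7$. We write $n+1=2m$, so that $m$ is even and $m\geq4$. Let $\Sigma=S^{4m-1}$, and let $\vartheta$ be its bounding framing changed by a generator of $\pi_{4m-1}(\SO)\cong\ZZ$.

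We show that this framed sphere has no stably complex null-bordism of the kind given by Proposition \ref{prop:bordism}. The computation is a form of the one used in \cite{BCS15} to exclude Stein fillings, and we include it in full. Let $B_j$ be the Bernoulli numbers, and $\ZZ_{(2)}$ the ring of rational numbers with odd denominator. By the von Staudt--Clausen theorem, $2B_j\in\ZZ_{(2)}$ for all $j$.

\begin{lemma}\label{lem:bernoulli}
For even $j\geq2$, we have $2B_j-1\in j\,\ZZ_{(2)}$.
\end{lemma}

\begin{proof}
The formula for the power sum $0^j+1^j$ reads
$$
1=\sum_{i=0}^j\binom ji B_{j-i}\frac{2^{i+1}}{i+1}
=2B_j+j\sum_{i=1}^j\binom{j-1}{i-1}\,2B_{j-i}\,\frac{2^i}{i(i+1)} .
$$
Each term of the last sum lies in $\ZZ_{(2)}$.
\end{proof}

\begin{proposition}\label{prop:obstruction}
For this framed sphere, and any framed conformal embedding $P\to M_f$, the map $\phi_f$ is not symplectically isotopic to a product of Dehn twists.
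\end{proposition}

\begin{proof}
Suppose otherwise, and let $W$ be the stably complex manifold of Proposition \ref{prop:bordism}. Put $X=W\cup_\Sigma D^{4m}$. The stable complex tangent bundle of $W$, trivialized over $W_0$, defines a class
$$
E\in K(X,W_0\cup D^{4m}).
$$
The framing $\vartheta$ differs from the framing of the disc by a generator. Hence the stable tangent bundle of $X$ is
\begin{equation}\label{eqn:tangent}
TX=E_\RR+\pi^*\xi ,
\end{equation}
where $\pi\colon X\to S^{4m}$ has degree one and $\xi$ generates $\widetilde{KO}(S^{4m})$. As $8$ divides $4m$, we have $\ch(\xi\otimes\CC)[S^{4m}]=\epsilon$ with $\epsilon=\pm1$.

The pair $(X,W_0\cup D^{4m})$ has no cells of dimension below $2m$. So $\ch_j(E)=0$ for $j<m$, and $\ch_m(E)$ is the image of an integral class $x$ with $c_m(E)=\pm(m-1)!\,x$. Since $(m-1)!$ is even, \eqref{eqn:tangent} gives $w_i(X)=0$ for $0<i\leq2m$. Thus $X$ is spin and its middle Wu class vanishes. In particular, the integer $q=x^2[X]$ is even. We put $y=\ch_{2m}(E)[X]$.

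For a real vector bundle $F$ we have
$$
\log\widehat A(F)=-\sum_{j\geq2\text{ even}}\frac{B_j}{2j}\,\ch_j(F\otimes\CC).
$$
By the index theorem for the Dirac operator, with and without coefficients in $E$, the following numbers are integers:
\begin{align*}
k&=\big(\widehat A(X)\ch(E)\big)[X]=y-\frac{B_m}{m}\,q,\\
l&=\widehat A(X)[X]=\frac12\Big(\frac{B_m}{m}\Big)^2q-\frac{B_{2m}}{2m}\,y-\epsilon\,\frac{B_{2m}}{4m}.
\end{align*}
Eliminating $y$ and multiplying by $8m$, we obtain
\begin{equation}\label{eqn:parity}
8ml=2B_m\cdot q\cdot\frac{2B_m-2B_{2m}}{m}-2k\cdot 2B_{2m}-\epsilon\cdot2B_{2m}.
\end{equation}
By Lemma \ref{lem:bernoulli}, the fraction in \eqref{eqn:parity} lies in $\ZZ_{(2)}$, and $2B_{2m}$ is a unit of this ring. As $q$ is even, every term of \eqref{eqn:parity} except the last lies in $2\ZZ_{(2)}$. This is a contradiction.
\end{proof}

\begin{remark}
The parity of $q$ is where $n=3$ is excluded. For $m=2$ it can be odd, as it is for the quaternionic projective plane.
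\end{remark}

\section{The smooth isotopy class}\label{sec:isotopy}

We keep $n$, $\Sigma$ and $(P,\phi)$ as in Section \ref{sec:spheres}. It remains to compose $\phi$ with Dehn twists so as to make it smoothly trivial. We do this in one convenient Milnor fibre.

Let $f_0=z_0^{a_0}+\dots+z_n^{a_n}$, where the $a_i$ are distinct primes larger than $d(P)$ and than $3$, and let $V$ be its compact Milnor fibre. The eigenvalues of the monodromy are roots of unity of order $a_0\cdots a_n$ \cite{Bri66}. So the characteristic polynomial takes the values $\pm1$ at $1$ and at $-1$. It follows that the intersection form on $H=H_n(V;\ZZ)$ is unimodular, and that the Kervaire form $\mu\colon H\to\ZZ/2$ of the canonical framing has Arf invariant zero \cite{Lev66}. By \cite{Wal62}, $V$ is a connected sum of copies of $S^n\times S^n$ with an open disc removed.

Put $\Gamma=\pi_0\Diff(V,\bd V)$. We identify $\Theta_{2n+1}$ with the subgroup of $\Gamma$ of classes supported in a disc. We use two known facts.

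\begin{enumerate}
\item[(E)] The twists along vanishing cycles generate the whole group of isometries of $H$ that preserve $\mu$. This is Janssen's theorem on skew-symmetric vanishing lattices (\cite{Jan83}, see \cite[Th\'eor\`eme 3]{Bea86}). It applies because $f_0$ deforms to an $E_6$ singularity.

\item[(F)] A class in $\Gamma$ that acts trivially on $H$, and preserves the stable real framing of $V$ up to homotopy, lies in $\Theta_{2n+1}$. Indeed, by Kreck's theorem \cite{Kre79}, the subgroup acting trivially on $H$ is an extension of $\operatorname{Hom}(H,S\pi_n\SO(n))$ by $\Theta_{2n+1}$. Here $S\pi_n\SO(n)$ is the image of $\pi_n\SO(n)$ in $\pi_n\SO(n+1)$. For $n\equiv3\pmod4$ it injects into $\pi_n\SO$, and the resulting element of $\operatorname{Hom}(H,\pi_n\SO)$ is the change of stable framing; see \cite{Kra20}.
\end{enumerate}

\begin{definition}
A \emph{framed filling} of $\psi\in\Gamma$ is a compact manifold $Z$ with $\bd Z=Y(V,\psi)$, together with a stable real framing of the complement of an interior point that restricts to the canonical framing on a page.
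\end{definition}

The class of $\phi_{f_0}$ has the framed filling $W_0\cup_\Sigma D^{2n+2}$, by Lemma \ref{lem:W0}. A word in twists along vanishing cycles also has one, obtained by attaching one handle to $V\times D^2$ for each letter. For a positive letter, the framing extends over the handle because its union with $V\times D^2$ is part of a Morsification of $f_0$ in $\CC^{n+1}$. A negative letter gives the same piece with the base disc reflected.

\begin{lemma}\label{lem:compare}
Let $\psi_0,\psi_1\in\Gamma$ have framed fillings $Z_0,Z_1$, and suppose that they act in the same way on $H$. Then $\psi_0^{-1}\psi_1\in bP_{2n+2}$. Up to sign, it is $(\sign Z_1-\sign Z_0)/8$ times the Milnor sphere, which generates $bP_{2n+2}$.
\end{lemma}

\begin{proof}
The canonical framing extends over the mapping torus of $\psi_i$, so $\psi_i$ preserves it up to homotopy. By (F), $\psi_0^{-1}\psi_1$ corresponds to a homotopy sphere $\Sigma'$. With a suitable orientation of $\Sigma'$, there is a diffeomorphism
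$$
Y(V,\psi_1)\cong Y(V,\psi_0)\#\Sigma'
$$
which is the identity on a page. Use it to glue $Z_1$ to the boundary connected sum of $Z_0$ and $\Sigma'\times[0,1]$. We obtain a manifold $Z$ with boundary $\Sigma'$ and signature $\pm(\sign Z_1-\sign Z_0)$.

Both pieces are stably framed away from a point, and the framings agree on a page. The hypersurface along which we glue is obtained from that page by attaching cells of dimension at least $n+1$. The products of these cells with an interval have dimension at least $n+2$. So $TZ$ is stably trivial over the $(n+1)$-skeleton of $Z$.

By surgery below the middle dimension, we make $Z$ $n$-connected while keeping this property and the signature. Then $Z$ has the homotopy type of a wedge of $(n+1)$-spheres, so it is parallelizable. The statement follows from \cite{KM63}.
\end{proof}

\begin{proposition}\label{prop:word}
The class of $\phi_{f_0}$ in $\Gamma$ is represented by a product of Dehn twists.
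\end{proposition}

\begin{proof}
The map $\phi_{f_0}$ preserves the stable framing, and hence $\mu$. By (E), some word $\tau$ in twists along vanishing cycles has the same action on $H$. By Lemma \ref{lem:compare}, $\tau^{-1}\phi_{f_0}\in bP_{2n+2}$. It remains to write the Milnor sphere as a product of twists.

Take two vanishing cycles forming an $A_2$ configuration, with twists $\tau_1,\tau_2$. As $n$ is odd, $(\tau_1\tau_2)^6$ acts trivially on $H$. Its filling by twelve handles has the same intersection form as the Milnor fibre of
$$
z_0^3+z_1^2+\dots+z_n^2+z_{n+1}^6 .
$$
This form is $\pm E_8$ plus a radical of rank two, so its signature is $\pm8$. Compare with the filling $V\times D^2$ of the identity. By Lemma \ref{lem:compare}, $(\tau_1\tau_2)^6$ generates $bP_{2n+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trivial}]
By Proposition \ref{prop:word}, there is a product $\tau$ of Dehn twists in $V$ such that $\tau^{-1}\phi_{f_0}$ is smoothly isotopic to the identity relative to a neighborhood of $\bd V$.

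Let $f$ have multiplicity at least $d(V)$, and take a framed conformal embedding $V\to M_f$ from Theorem \ref{thm:embedding}. Extend $\tau^{-1}\phi_{f_0}$ by the identity to a symplectomorphism $\psi$ of $M_f$. It is smoothly isotopic to the identity.

The extension of $\tau$ is a product of Dehn twists in $M_f$. The extension of $\phi_{f_0}$ is the map $\phi_f$ associated with the framed conformal embedding $P\to V\to M_f$. If $\psi$ were symplectically isotopic to a product of Dehn twists, the same would hold for $\phi_f$. This is excluded by Proposition \ref{prop:obstruction}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $n\equiv3\pmod4$, we apply Theorem \ref{thm:trivial}. If $n\equiv0\pmod4$, there is a homotopy sphere of dimension $2n+1$ with nonzero $\alpha$-invariant \cite{Hit74}. It bounds no spin manifold, and so no $n$-connected manifold. Hence Theorem \ref{thm:smooth} applies.

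In the remaining cases, $n\neq8,11$. For such $n\geq 4$, Burklund and Senger \cite{BS24} proved that a homotopy $(2n+1)$-sphere which bounds an $n$-connected manifold lies in $bP_{2n+2}$. So Theorem \ref{thm:smooth} applies whenever $\Theta_{2n+1}\neq bP_{2n+2}$.
\end{proof}

\end{document}
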